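\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\pts}{\mathcal{P}}
\newcommand{\lines}{\mathcal{L}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Near-extremal Szemer\'edi--Trotter configurations are rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Szemer\'edi--Trotter theorem, $N$ points and $N$ lines in the real plane have $O(N^{4/3})$ incidences. Katz and Silier showed that a configuration with $N^{4/3-\eps}$ incidences has a dense part which is described by about $N^{1/3}$ real parameters. We show that, up to projective transformations, no continuous parameters are needed. Such a configuration contains an infinitesimally rigid configuration with $N^{4/3-O(\eps)}$ incidences, and this part is defined over a number field. The same holds for unequal numbers of points and lines. The main step shows that the points of a near-extremal example are evenly distributed in suitable cells.
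\end{abstract}

\section{Introduction}

An incidence is a pair $(p,l)$ consisting of a point and a line through it. A \emph{configuration} is a triple $(\pts,\lines,E)$, where $\pts$ and $\lines$ are finite sets of points and lines in $\RR^2$, and $E$ is a set of incidences between them. The size of $E$ is governed by the following theorem \cite{ST}.

\begin{thm}[Szemer\'edi--Trotter]\label{ST}
There is a constant $D\ge1$ such that every configuration with $m$ points and $n$ lines satisfies
$$|E|\le D\big((mn)^{2/3}+m+n\big).$$
\end{thm}

Integer grids attain this bound up to a constant. So do the analogous grids in other number fields, by work of Guth and Silier \cite{GS} and of Currier \cite{Cu}. Katz and Silier \cite{KS} study the converse, allowing the loss of a small power.

\bigskip

{\bf Inverse Szemer\'edi--Trotter problem.} Describe the configurations of $N$ points and $N$ lines which have at least $N^{4/3-\eps}$ incidences.

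\bigskip

They give a recipe with $O(N^{1/3})$ real parameters which recovers a dense part of every such configuration. For configurations within a constant factor of the maximum, Solymosi \cite{So} found small complete subconfigurations, and Currier, Solymosi and Yu \cite{CSY} showed that boundedly many points locally determine a positive fraction of the rest (see also \cite{DGOS}). Cartesian products and lattices are treated in \cite{SS,DSS}. One motivation of \cite{KS} was to improve the exponent $4/3$ for unit distances, and OpenAI \cite{OAI} has since obtained such an improvement. For lines, where the exponent is attained, we ask whether arithmetic is the only way to come close to it. Can a near-extremal configuration depend on a transcendental number, or move at all?

To make this precise, choose an affine chart in which no line is vertical. Write points as $(x,y)$ and lines as $y=sx+b$. A \emph{deformation} assigns velocities $v=(\dot x,\dot y)$ to the points and $w=(\dot s,\dot b)$ to the lines, so that
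\begin{equation}\label{def}
\dot y-s\dot x=\dot s x+\dot b\qquad\text{at every incidence of }E.
\end{equation}
Velocities are tangent vectors to the projective plane and its dual, so the notion does not depend on the chart. Each $3\times3$ matrix $\tau$ generates a projective flow, whose velocities $v_\tau(x,y)$ and $w_\tau(s,b)$ are polynomials. These deformations are \emph{trivial}. A configuration is \emph{rigid} if it has no others. A derivation of the field of coordinates gives a deformation, which is why rigidity has arithmetic consequences.

Here is a sketch of why one might expect rigidity. Suppose that the points are spread evenly over the unit square and the slopes over the unit interval. Sort the incidences by the values of $x$ and $s$ to accuracy $\delta$, and by the height of the line over the given interval of $x$ to accuracy $\delta^2$. There are about $\delta^{-4}$ classes, and each point or line takes part in about $\delta^{-1}$ of them. Applying Theorem \ref{ST} to each class gives back exactly $N^{4/3}$. So any further subdivision which costs nothing would improve the bound. If the velocities are bounded, then subdividing by the value of \eqref{def} to accuracy $\delta$ costs nothing. The velocity of a point must therefore be essentially a function of its position, and a measurable velocity field which preserves lines is projective.

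Nothing in the problem says that the points are spread evenly. They might form a Cantor set with gaps of wildly different sizes. Most of our work goes into removing this assumption.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $K\ge2$, and let $(\pts,\lines,E)$ be a configuration with $m\ge1$ points and $n\ge1$ lines such that
\begin{equation}\label{hyp}
|E|\ge K^{-1}(mn)^{2/3}\qquad\text{and}\qquad |E|\ge K^C(m+n).
\end{equation}
Then it contains a rigid configuration with at least $K^{-C}m$ points, $K^{-C}n$ lines and $K^{-C}|E|$ incidences. After a projective transformation, all points and lines of this subconfiguration have coordinates in a number field.
\end{thm}

For $m=n=N$ and $K=N^\eps$, this reduces the $N^{1/3}$ parameters of \cite{KS} to none. It also gives a decomposition of arbitrary configurations, and a power saving for all configurations which are far from algebraic.

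\begin{cor}\label{decomp}
Let $K\ge2$. In any configuration with $m$ points and $n$ lines, all but $K^{-1}(mn)^{2/3}+K^C(m+n)$ incidences can be partitioned into $O(K^{C+1})$ rigid configurations. Each is projectively equivalent to a configuration over a number field.
\end{cor}

\begin{cor}\label{saving}
There is an absolute $c>0$ such that the following holds. Let $\pts$ be a set of $N$ points, and suppose that no projective transformation sends more than $M$ of them to points with algebraic coordinates. Then $\pts$ has $O\big(N^{4/3}(M/N)^c\big)$ incidences with any $N$ lines.
\end{cor}

A power of $K$ must be lost in Theorem \ref{main}, as one sees from a union of $K^3$ generic translates of a grid example. Some form of the second hypothesis in \eqref{hyp} is needed, since finite subgroups of cubic curves span quadratically many three-point lines and move with the curve. The field also matters. The grid of polynomials of bounded degree in $\mathbb F_2[t]$ has on the order of $N^{4/3}$ incidences and depends essentially on $t$.

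Theorem \ref{main} is not a complete classification. It does not identify the rigid part with a piece of a grid, and it gives no useful bound on the degree of the number field. The proof uses compactness, so $C$ is not explicit.

In Section \ref{expSection} we pass to a subconfiguration which cannot be subdivided more efficiently than a grid. In Section \ref{crossSection} we find two families of lines whose levels cut it into cells of comparable mass. This is modelled on the two-bush decomposition of \cite{KS}, and we take from that paper the idea of counting crossings inside cells. In Section \ref{affSection} we differentiate the other level functions in these coordinates, and deduce that the points are evenly distributed in a suitable cell. Section \ref{rigSection} then carries out the sketch above.

\section{Extremal examples and expansion}\label{expSection}

Let $\mu$ be a probability measure on a finite set of incidences. The \emph{mass} $\mu(A)$ of a set of points is the measure of the incidences whose point lies in $A$. The mass $\mu(B)$ of a set of lines is defined in the same way. We call a product $A\times B$ a \emph{box}.

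\begin{defn}
We say that $\mu$ is \textbf{$(C_0,\eps)$-expanding} if every box satisfies
$$\mu(A\times B)\le C_0\big(\mu(A)\mu(B)\big)^{2/3}+\eps .$$
It is an \textbf{$\eps$-expander} if it is $(3,\eps)$-expanding and no single point or line has mass more than $\eps$.
\end{defn}

The inequality is a discrete form of the $L^{3/2}\to L^3$ estimate for the Radon transform \cite{OS}. We will use it through the following consequence of H\"older's inequality.

\begin{lem}\label{boxes}
If $\mu$ is $(C_0,\eps)$-expanding, then
$$\mu\Big(\bigcup_{i=1}^rA_i\times B_i\Big)\le C_0\Big(\sum_i\mu(A_i)\Big)^{2/3}\Big(\sum_i\mu(B_i)^2\Big)^{1/3}+r\eps .$$
The same holds with the roles of points and lines exchanged.
\end{lem}

We find an expander by the familiar device of choosing a densest subgraph.

\begin{lem}\label{core}
For each $0<\eps<1/20$ there is $C$ such that every configuration satisfying \eqref{hyp} has subsets $\pts'\subset\pts$ and $\lines'\subset\lines$ with the following properties, where $E'=E\cap(\pts'\times\lines')$.
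\begin{enumerate}
\item $|\pts'|\ge K^{-C}m$, $|\lines'|\ge K^{-C}n$ and $|E'|\ge K^{-C}|E|$.
\item The uniform measure $\mu$ on $E'$ is an $\eps$-expander, and the bipartite graph $E'$ has minimum degree at least $3$.
\item Let $A\subset\pts'$ and $B\subset\lines'$ satisfy $\mu(A\times B)\ge\eps$. If each vertex of this graph outside $A\cup B$ has at most one neighbour in $A\cup B$, then $A=\pts'$ and $B=\lines'$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\beta=2/3-\eps/2$ and $e(A,B)=|E\cap(A\times B)|-D(|A|+|B|)$. Choose nonempty sets $\pts',\lines'$, of sizes $m',n'$, which maximize $e(\pts',\lines')/(m'n')^\beta$. Write $e'=e(\pts',\lines')$. If $C$ is large then $e(\pts,\lines)\ge|E|/2$. Maximality and Theorem \ref{ST} give
$$\frac{|E|}2\Big(\frac{m'n'}{mn}\Big)^{\beta}\le e'\le D(m'n')^{2/3}\le DK|E|\Big(\frac{m'n'}{mn}\Big)^{2/3}.$$
Hence $m'n'\ge K^{-C_1}mn$ and $e'\ge K^{-C_1}|E|$, where $C_1$ depends only on $\eps$. This proves (1). By \eqref{hyp}, taking $C$ large also ensures that
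$$\kappa:=D(m'+n')/e'\le\eps/20 .$$
Note that $|E'|=(1+\kappa)e'$.

If $A\subset\pts'$ and $B\subset\lines'$ have densities $a$ and $b$, maximality gives
\begin{equation}\label{max}
|E\cap(A\times B)|\le e'(ab)^\beta+D(|A|+|B|).
\end{equation}
Taking $A=\pts'\setminus\{p\}$ and $B=\lines'$ shows that $p$ has degree at least $\beta e'/m'\ge3$, and so has mass at least $1/(2m')$. The corresponding bounds hold for lines. Thus $a\le2\mu(A)$ and $b\le2\mu(B)$. Since $t^\beta\le t^{2/3}+\eps/2$ on $[0,1]$, inequality \eqref{max} shows that $\mu$ is $(3,\eps)$-expanding. Every degree is at most $m'+n'\le\kappa e'$. This proves (2).

For (3), put $t=1-(a+b)/2$. By \eqref{max} we have $1-t\ge\sqrt{ab}\ge(ab)^\beta\ge\eps/2$. At most $2t(m'+n')$ edges join $A\cup B$ to its complement. Applying \eqref{max} to $A\times B$ and to the complementary box, we get
$$1\le(1-t)^{2\beta}+t^{2\beta}+2\kappa t .$$
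As $2\beta\ge6/5$, we have $1-(1-t)^{2\beta}-t^{2\beta}\ge\frac25t(1-t)$. So either $t=0$ or $1-t\le5\kappa<\eps/2$. The second is impossible.
\end{proof}

\section{Crossings, levels and cell decompositions}\label{crossSection}

In this section and the next, $\mu_j$ is a sequence of $\eps_j$-expanders with $\eps_j\to0$, each in a chart without vertical lines. We usually suppress $j$. The symbol $o(1)$ refers to $j\to\infty$ with all other parameters fixed. We will only apply Lemma \ref{boxes} to a number of boxes bounded independently of $j$, so its error term is $o(1)$.

\begin{lem}\label{pencil}
Every family of concurrent or parallel lines, and every set of collinear points, has mass $o(1)$, uniformly in the family or set.
\end{lem}

\begin{proof}
Split the family into at most $r+1$ parts $B_i$ of mass at most $1/r+\eps_j$. Let $A_i$ be the set of points on lines of $B_i$, other than the common point. The $A_i$ are disjoint and the common point has mass at most $\eps_j$. By Lemma \ref{boxes} the family has mass at most $3r^{-1/3}+o(1)$, for every $r$. The statement for points is dual.
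\end{proof}

The next lemma takes the place of the crossing number inequality in \cite{Sz,KS}. Its cells are built from levels, as in \cite{Ma}.

\begin{lem}[Crossing inequality]\label{cross}
Fix $k$ and $\chi>0$. Suppose that each line $l$ is given a subset $S_l$ which is a union of at most $k$ intervals. Suppose also that
$$\sum_{l\ne l',\ S_l\cap S_{l'}\neq\emptyset}\mu(l)\mu(l')\le\chi .$$
Then the incidences $(p,l)$ with $p\in S_l$ have measure $O(\chi^{1/3})+o(1)$, with an absolute implied constant.
\end{lem}

\begin{proof}
Fix $\eta>0$, and give each endpoint of $S_l$ the weight $\mu(l)$. Choose at most $2k^2/\eta$ vertical lines so that each open slab $\Sigma$ in their complement contains endpoints of total weight at most $\eta/k$. The points on these vertical lines have mass $o(1)$. If $B_\Sigma$ is the set of lines with an endpoint in $\Sigma$, then $\sum\mu(B_\Sigma)^2\le2\eta$. So the boxes $\Sigma\times B_\Sigma$ have total measure $O(\eta^{1/3})+o(1)$.

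In each remaining incidence the line is \emph{active} in the slab of the point, meaning that $l\cap\Sigma\subset S_l$. Let $\chi_\Sigma$ be the mass of the ordered pairs of active lines which cross in $\Sigma$. Then $\sum\chi_\Sigma\le\chi$.

Fix $\Sigma$ and $0<\gamma<1$. For $q\in\Sigma$, let $u(q)$ be the mass of the active lines strictly below $q$. Divide $\Sigma$ into $O(1/\gamma)$ \emph{bands} according to the value of $\lfloor(u-c)/\gamma\rfloor$. The total variation of $u$ along an active line is the mass of the active lines which cross it in $\Sigma$. Each time an active line $l$ passes from one band to another, record an \emph{entry} of weight $\mu(l)$. Averaging over $c\in[0,\gamma)$, we may choose $c$ so that the entries have total weight at most $\chi_\Sigma/\gamma$.

Cut each band by vertical walls so that the entries strictly between consecutive walls have weight at most $\gamma$. This takes at most $\chi_\Sigma/\gamma^2$ walls in all. Our cells are the walls and the parts of bands between them. By Lemma \ref{pencil}, the active lines which meet a given band at a given abscissa have mass at most $\gamma+o(1)$. So the set $B$ of active lines meeting a given cell has mass at most $2\gamma+o(1)$. Summing over the cells of $\Sigma$ gives
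$$\sum\mu(B)^2=O(\chi_\Sigma+\gamma)+o(1).$$
Apply Lemma \ref{boxes} to the cells of all slabs, which are disjoint. Then let $\gamma\to0$ and finally $\eta\to0$.
\end{proof}

We now introduce coordinates which depend only on the order structure of the configuration. The \emph{rank} $\sigma(l)$ of a line is the mass of the lines whose slope is at most that of $l$. By Lemma \ref{pencil} it is asymptotically uniform on $[0,1]$. From now on an \emph{interval} of ranks is a set $J=(r,r']\subset(0,1]$ with rational endpoints, and $\lines_J$ is the set of lines with rank in $J$. We write $J<J'$ if $J$ lies entirely to the left of $J'$. In that case all slopes in $\lines_J$ are less than all slopes in $\lines_{J'}$.

\begin{defn}[Levels]
The \textbf{level} $u_J(q)$ of $q\in\RR^2$ is the mass of the lines of $\lines_J$ strictly below $q$.
\end{defn}

Write $\ell_s(x,y)=y-sx$. Directly from the definition,
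\begin{equation}\label{star}
u_J(q')>u_J(q)\quad\Longrightarrow\quad \ell_s(q')>\ell_s(q)\ \text{ for the slope $s$ of some line in $\lines_J$.}
\end{equation}

Send an incidence $(p,l)$ to the pair $(z,\sigma(l))$, where $z=(u_J(p))_J$ lies in a countable product of copies of $[0,1]$. Passing to a subsequence, we may assume that the images of the $\mu_j$ converge weakly to a probability measure $\pi$. The expansion inequality passes to the limit, first for sets with null boundary and then, by approximation, for all Borel sets. So Lemma \ref{boxes} holds for $\pi$, with no error term.

\begin{lem}\label{atomless}
Under $\pi$, the conditional law of $\sigma$ given $z$ almost surely has no atoms.
\end{lem}

\begin{proof}
Otherwise $\pi\{\sigma=g(z)\}>0$ for some Borel function $g$. Divide $[0,1]$ into $r$ equal parts $T_i$. This event is covered by the boxes $g^{-1}(T_i)\times T_i$, so its measure is at most $3r^{-1/3}$ for every $r$.
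\end{proof}

The following is our substitute for the two-bush decomposition.

\begin{thm}[Two families of levels]\label{chart}
There are a rational $t\in(0,1)$ and intervals $J'<J''$ in $(0,t]$ such that the image of $\pi|_{\{\sigma>t\}}$ under
$$\Phi=(-u_{J'},\,u_{J''})$$
is not singular with respect to Lebesgue measure on $\RR^2$.
\end{thm}

\begin{proof}
By Lemma \ref{atomless} there is a rational $t$ such that, for a set of $z$ of positive measure, both $\sigma<t$ and $\sigma>t$ have positive conditional probability. Suppose the theorem fails for this $t$. There are countably many pairs of intervals, so we can find a compact set $Z_0$ with
$$\theta:=\pi\big(Z_0\times[0,t)\big)>0$$
whose image under $(u_{J'},u_{J''})$ has area zero for all $J'<J''$ in $(0,t]$.

Divide $(0,t]$ into $M$ equal intervals $J_1,\dots,J_M$, and write $u_i=u_{J_i}$ and $\lines_i=\lines_{J_i}$. For the rest of the proof we consider only lines in these $M$ families. Fix $\delta<1/(2M)$. Using Lemma \ref{pencil}, cut each line, away from its crossings, into at most $1/\delta+1$ pieces. We arrange that the lines crossing each piece have mass between $\delta$ and $2\delta$, except for one last piece, where the mass is less than $\delta$. Every $u_i$ varies by at most $2\delta$ along a piece.

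A piece of a line in $\lines_i$, other than the last, is \emph{good} if for some $k\ne i$ it is crossed by mass at least $\delta/(2M)$ from $\lines_k$. All other pieces are \emph{bad}.

\emph{Bad pieces.} A bad piece other than the last is crossed by mass at least $\delta/2$ from its own family. So the bad pieces of any one line are crossed by total mass at most $4/M+\delta+o(1)$. By Lemma \ref{cross}, the incidences on bad pieces have measure $O(M^{-1/3})+o(1)$.

\emph{Good pieces.} For $0\le c<\mu(\lines_k)$, the set $\{u_k>c\}$ is the region strictly above a polygonal graph $\Gamma_{k,c}$ made of segments of lines of $\lines_k$. If $i\neq k$, every line of $\lines_i$ crosses $\Gamma_{k,c}$ exactly once, and all cross it in the same direction. Along $\Gamma_{k,c}$ the function $u_i$ is therefore the mass of the lines of $\lines_i$ already crossed, counted from one end. It follows that the lines of $\lines_i$ which meet $\Gamma_{k,c}$ where $u_i$ lies in a given range of length $r$ have mass at most $r+o(1)$.

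On a good piece of type $(i,k)$, the function $u_k$ is monotone and changes by at least $\delta/(2M)$. So the piece meets $\Gamma_{k,c}$ for some multiple $c$ of $\delta/(4M)$. Let $Q$ be a square of the $\delta$-grid. Let $A_Q$ be the set of points with $(u_i,u_k)\in Q$, and let $B_Q$ be the set of lines with a good piece of type $(i,k)$ containing a point of $A_Q$. There are $O(M)$ possibilities for $c$, and the value of $u_i$ at the crossing is determined up to $O(\delta)$. Hence
$$\mu(B_Q)=O(M\delta)+o(1).$$

Let $U$ be the open set of $z$ such that each projection $(u_i,u_k)$, $i\ne k$, is at distance less than $\delta$ from the corresponding projection of $Z_0$. The projections of $Z_0$ are compact and null. So each projection of $U$ meets at most $\omega\delta^{-2}$ squares, where $\omega\to0$ as $\delta\to0$ with $M$ fixed. By Lemma \ref{boxes}, applied once for each type, the incidences on good pieces with $z\in U$ have measure $O\big(M^2(\omega M^2)^{1/3}\big)+o(1)$.

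The incidences with $z\in U$ and $\sigma<t$ have measure at least $\theta-o(1)$. Letting $j\to\infty$ and then $\delta\to0$, we obtain $\theta=O(M^{-1/3})$. This is false for large $M$.
\end{proof}

\section{The affine structure of cells}\label{affSection}

Theorem \ref{chart} says that the points are spread out in the coordinates $\Phi$. To return to affine coordinates we use three families of parallel lines, through the following elementary fact.

\begin{lem}\label{three}
Let $\eta>0$ be small, and let $a_1,a_2,X_1,X_2$ be real functions on a finite set. Suppose that the image of $(a_1,a_2)$ lies in $[-1,1]^2$ and meets every closed subsquare of side $\eta$. Put $a_3=a_1+a_2$ and $X_3=X_1+X_2$, and suppose that
$$a_i(q')>a_i(q)+\eta\quad\Longrightarrow\quad X_i(q')>X_i(q)\qquad(i=1,2,3).$$
Then there are $\lambda>0$ and $c_1,c_2$ such that $\lambda X_i+c_i=a_i+O(\sqrt\eta)$ for $i=1,2$, wherever $|a_1|,|a_2|\le1/2$.
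\end{lem}

\begin{proof}
For $i=1,2$ and $|r|\le0.9$, let $G_i(r)=\max\{X_i(q):a_i(q)\le r\}$. These functions are nondecreasing, and
\begin{equation}\label{sand}
G_i(a_i(q)-2\eta)<X_i(q)\le G_i(a_i(q)).
\end{equation}
Suppose that $r_1'+r_2'\ge r_1+r_2+10\eta$. Choose $q$ with $a_i(q)\in[r_i+2\eta,r_i+3\eta]$, and $q'$ with $a_i(q')\in[r_i'-\eta,r_i']$, for $i=1,2$. Then $a_3(q')>a_3(q)+\eta$, so
$$G_1(r_1)+G_2(r_2)<X_3(q)<X_3(q')\le G_1(r_1')+G_2(r_2').$$
Thus, for $r\ge0$, every increment of one function over length $r+10\eta$ exceeds every increment of the other over length $r$.

Let $\omega$ be the supremum of the increments of $G_1$ and $G_2$ over length $\sqrt\eta$. Then $\omega>0$. Applying the last statement twice shows that every increment of either function over length $\sqrt\eta+20\eta$ is at least $\omega$. So an increment over length $r$ lies between $\omega\lfloor r/(\sqrt\eta+20\eta)\rfloor$ and $\omega\lceil r/\sqrt\eta\rceil$. Take $\lambda=\sqrt\eta/\omega$ and use \eqref{sand}.
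\end{proof}

\begin{thm}[Uniform cells]\label{uniform}
After passing to a subsequence, there are a constant $C_0$, probability measures $\mu_j'\le M_j\mu_j$ with $M_j\eps_j\to0$, and affine coordinates depending on $j$, such that:
\begin{enumerate}
\item $\mu_j'$ is $(C_0,o(1))$-expanding;
\item its points lie in $[-1,1]^2$ and its lines have slopes in $[-1,0]$;
\item every weak limit of the distributions of its points has bounded density.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Differentiation.} Take $t$ and $\Phi$ from Theorem \ref{chart}. For vectors, let $<$ mean strict inequality in both coordinates. Suppose $\Phi(q)<\Phi(q')$. By \eqref{star}, the affine function $s\mapsto\ell_s(q')-\ell_s(q)$ is negative at a slope of $\lines_{J'}$ and positive at a slope of $\lines_{J''}$. Therefore
\begin{equation}\label{mono}
\Phi(q)<\Phi(q')\quad\Longrightarrow\quad \ell_s(q)<\ell_s(q')\ \text{ for all slopes $s$ of lines of rank greater than $t$.}
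\end{equation}
In particular $u_J(q)\le u_J(q')$ for all $J\subset(t,1]$. This monotonicity passes to the support $Z$ of the law of $z$. For such $J$ and $a\in\RR^2$, put
$$F_J(a)=\sup\{u_J(z):z\in Z,\ \Phi(z)<a\},$$
with $\sup\emptyset=0$. Then $F_J(\Phi(z))\le u_J(z)\le F_J(a)$ whenever $z\in Z$ and $\Phi(z)<a$.

A real function on $\RR^2$ which is nondecreasing in each variable is differentiable almost everywhere \cite{CC}. By this fact, Theorem \ref{chart}, Lemma \ref{atomless} and the Lebesgue differentiation theorem, there is $a_0\in\RR^2$ with the following properties.
\begin{itemize}
\item Each $F_J$ is differentiable at $a_0$. Its derivative is a linear form $g_J$ with nonnegative coefficients.
\item For each interval $J\subset(0,1]$ there is $d_J\ge0$ such that, on the disc of radius $h$ about $a_0$, the image of $\pi|_{\{\sigma\in J\}}$ differs from $d_J$ times Lebesgue measure by $o(h^2)$ in total variation as $h\to0$.
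\item The map $J\mapsto d_J$ comes from a finite measure without atoms, and $d_{(t,1]}>0$.
\end{itemize}

Put $\xi=(\Phi-a_0)/h$. Given finitely many intervals $J\subset(t,1]$ and a tolerance $\eta'>0$, define the \emph{window} $W$ to be the set of points $p$ of the $j$th configuration such that $\|\xi(p)\|_\infty\le2$ and
$$|u_J(p)-F_J(a_0)-h\,g_J(\xi(p))|<\eta'h\qquad\text{for the given }J.$$
For small $h$, these inequalities hold at every $z\in Z$ with $\|\xi\|_\infty\le2$, so they exclude points of mass only $o(1)$. Hence, for each fixed polygon $R\subset[-2,2]^2$ and each interval $J\subset(0,1]$,
\begin{equation}\label{dens}
h^{-2}\mu\{(p,l):p\in W,\ \xi(p)\in R,\ \sigma(l)\in J\}\longrightarrow d_J\operatorname{area}(R)
\end{equation}
as first $j\to\infty$ and then $h\to0$. In particular $\xi(W)$ becomes dense in $[-2,2]^2$. Below we always choose the intervals first, then $\eta'$, then $h$, and then $j$.

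\emph{Few lines meet the window.} Let $W_0$ be the part of $W$ where $\|\xi\|_\infty\le1$, and let $J\subset(t,1]$ be one of the given intervals. Choose $q,q'\in W$ with $\xi(q)<(-1,-1)$ and $\xi(q')>(1,1)$. By \eqref{mono}, a line of $\lines_J$ through a point of $W_0$ passes above $q$ and below $q'$, and a line of $\lines_J$ below $q$ is also below $q'$. So
\begin{equation}\label{few}
\mu\{l\in\lines_J: l\text{ meets }W_0\}\le u_J(q')-u_J(q)=O\big((|g_J|+\eta')h\big).
\end{equation}
Since $\mu(W_0)=O(h^2)$, expansion and \eqref{dens} give $d_J=O\big((|g_J|+\eta')^{2/3}\big)$. Hence $d_J>0$ implies $g_J\ne0$.

\emph{Parallel lines.} Let $\phi$ be a unit linear form and let $\eta>0$. Suppose that $J^-<J^+$ lie in $(t,1]$ and that the directions of $g_{J^-}$ and $g_{J^+}$ are sufficiently close to $\phi$. Take $\eta'$ small. If $q,q'\in W$ and $\phi(\xi(q'))>\phi(\xi(q))+\eta$, then both $u_{J^-}$ and $u_{J^+}$ increase strictly from $q$ to $q'$. By \eqref{star},
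\begin{equation}\label{par}
\phi(\xi(q'))>\phi(\xi(q))+\eta\quad\Longrightarrow\quad\ell_s(q')>\ell_s(q)
\end{equation}
for every real $s$ between the slopes of $\lines_{J^-}$ and those of $\lines_{J^+}$.

Choose intervals $H_1<\dots<H_5$ in $(t,1]$ with all $d_{H_i}>0$. Each contains infinitely many disjoint intervals $J$ with $d_J>0$. For $i=1,3,5$, let $\phi_i$ be a subsequential limit of the corresponding directions $g_J/|g_J|$.

We claim that $\phi_1,\phi_3,\phi_5$ are distinct. Suppose two of them equal $\phi$. Then for every $\eta$ we can arrange that \eqref{par} holds for all slopes of $\lines_H$, where $H$ is $H_2$ or $H_4$. Cut $W_0$ into $O(1/\eta)$ strips $A_i$ according to the value of $\phi(\xi)$ to accuracy $\eta$. Let $B_i$ be the set of lines of $\lines_H$ meeting $A_i$. By \eqref{par}, each line lies in $O(1)$ of the sets $B_i$. So \eqref{few} and \eqref{dens} give
$$\sum\mu(B_i)=O(h),\qquad\sum\mu(A_i)^2=O(\eta h^4),$$
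with constants independent of $\eta$. Lemma \ref{boxes} now gives $d_H=O(\eta^{1/3})$, which is false for small $\eta$. This proves the claim. Since the three forms have nonnegative coefficients, no two are proportional.

\emph{Affine coordinates.} For every $\eta$ we obtain slopes $s_1<s_3<s_5$ such that \eqref{par} holds for each pair $(\phi_i,s_i)$. Write $\ell_{s_3}=X_1+X_2$, where $X_1$ and $X_2$ are positive multiples of $\ell_{s_1}$ and $\ell_{s_5}$. The form $\phi_3$ is likewise a positive combination of $\phi_1$ and $\phi_5$. Otherwise some pair of points of $W$ would increase $\ell_{s_1}$ and $\ell_{s_5}$ while decreasing $\ell_{s_3}$.

Rescale the three forms by positive constants, independent of $\eta$, so that $\phi_3=\phi_1+\phi_5$ and so that $|\phi_1|,|\phi_5|\le1$ implies $\|\xi\|_\infty\le1$. Since $\eta$ was arbitrary, we can still arrange \eqref{par}. Put $a_1=\phi_1(\xi)$ and $a_2=\phi_5(\xi)$, and apply Lemma \ref{three} to the part of $W$ where $|a_1|,|a_2|\le1$. Take
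$$y=\lambda X_1+c_1,\qquad x=\lambda X_2+c_2$$
as new coordinates. On the set $W_1\subset W$ where $|a_1|,|a_2|\le1/2$, they are within $O(\sqrt\eta)$ of $a_1$ and $a_2$. A line of $\lines_{H_2}$ has its old slope between $s_1$ and $s_3$, so its new slope lies in $[-1,0]$.

\emph{The new measure.} Restrict $\mu$ to $W_1\times\lines_{H_2}$ and divide by $h^2$. By \eqref{dens}, the total mass of the resulting measure $\tilde\mu$ is bounded above and below. Let $\nu$ give each of its points the weight $\mu(p)/h^2$, and each of its lines the weight $\mu(l)/h$. By \eqref{dens} and \eqref{few}, $\nu$ has bounded total weight. All these bounds are independent of $\eta$. Since $(h^2\cdot h)^{2/3}=h^2$,
$$\tilde\mu(A\times B)\le3\big(\nu(A)\nu(B)\big)^{2/3}+\eps_jh^{-2}.$$
Repeatedly delete any point or line whose remaining $\tilde\mu$-mass is less than $c$ times its weight. If the constant $c$ is small, at least half of the mass survives. Normalize what is left to obtain $\mu_j'$. It is $(C_0,O(\eps_jh^{-2}))$-expanding, and $\mu_j'=O(h^{-2})\mu_j$.

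Finally let $\eta\to0$, choosing $h$ sufficiently small and then $j$ sufficiently large at each stage. This gives (1) and (2). Property (3) follows from \eqref{dens}, because $(x,y)$ is within $O(\sqrt\eta)$ of a fixed invertible linear function of $\xi$.
\end{proof}

\section{Rigidity of near-extremal examples}\label{rigSection}

We begin with the continuous statement to which the problem will be reduced. Lebesgue measure on incidences is taken in the coordinates $(x,y,s)$. The last step of the proof is the majority argument from linearity testing \cite{BLR}.

\begin{lem}\label{meas}
Let $V$ and $V^*$ be Borel assignments of velocities to points and to lines. Suppose they satisfy \eqref{def} on a bounded Borel set $S$ of incidences of positive Lebesgue measure. Then, for some $\tau$, we have $V=v_\tau$ on a set of positive area consisting of points which occur in $S$.
\end{lem}

\begin{proof}
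Removing a null set, assume that each line occurring in $S$ does so with a set of points of positive length. For a point $c$, let $N(c)$ be the set of $p\neq c$ such that the line $cp$ forms an incidence of $S$ with both $c$ and $p$. By Fubini's theorem and polar coordinates, $N(c)$ has positive area for almost every $(c,l)\in S$. So some line $l_0$ has infinitely many points $c$ with $(c,l_0)\in S$ and with the area of $N(c)$ bounded below. The sets $N(c)$ lie in a bounded region. Hence three of these points, say $c_1,c_2,c_3$, have $\Omega'=N(c_1)\cap N(c_2)\cap N(c_3)$ of positive area.

The projective group acts transitively on lines with three marked points. Subtracting a trivial deformation, we may therefore assume that $c_1,c_2,c_3$ have velocity zero. Choose a chart in which they are the points at infinity of the lines $x=0$, $y=0$ and $x+y=0$. Lines which form an incidence of $S$ with some $c_i$ now move parallel to themselves. Thus, on $\Omega'\setminus l_0$,
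$$V=(f_1(x),f_2(y)),\qquad f_1(x)+f_2(y)=f_3(x+y)$$
for some Borel functions $f_i$.

After a translation and dilation, $\Omega'$ contains all of $[-3,3]^2$ except for a set of area $\eta$, where $\eta$ is as small as we like. Fix $|h|\le2$. If $(x+h,y)$ and $(x,y+h)$ both lie in $\Omega'$, then
$$f_1(x+h)-f_1(x)=f_2(y+h)-f_2(y).$$
So both sides equal a single number $g(h)$, for all $x,y\in[-1,1]$ outside a set of length $O(\eta)$. The function $g$ is measurable. Choosing $x$ outside three such exceptional sets shows that $g(h+h')=g(h)+g(h')$ for $|h|,|h'|\le1$. Hence $g(h)=\kappa h$ for a constant $\kappa$.

By Fubini's theorem, $f_1(x)-\kappa x$ and $f_2(y)-\kappa y$ are constant on $[0,1]$ outside sets of length $O(\eta)$. So on a subset of $\Omega'$ of positive area, $V$ is the velocity field of a dilation and a translation, which is trivial.
\end{proof}

We say that two deformations \emph{agree} at $(p,l)$ if they give the same velocity to $p$ and the same velocity to $l$.

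\begin{thm}\label{macro}
There is an absolute $\eps_0>0$ such that every deformation of an $\eps_0$-expander agrees with some trivial deformation on a set of incidences of measure at least $\eps_0$.
\end{thm}

\begin{proof}
Suppose not. Take counterexamples with $\eps_j\to0$, and apply Theorem \ref{uniform}. Since $M_j\eps_j\to0$, the $j$th deformation agrees with any trivial one on a set of $\mu_j'$-measure $o(1)$, uniformly.

\emph{Normalization.} We may assume $C_0\ge1$. Put $\theta=C_0^{-3}/2$. Let $\rho_j$ be the infimum of those $\rho$ for which some $\tau$ satisfies
$$\mu_j'\{|v-v_\tau|\le\rho,\ |w-w_\tau|\le\rho\}\ge\theta .$$
There are finitely many sets of incidences, and on each the trivial deformations form a closed subspace. So $\rho_j>0$ for large $j$. Subtract a trivial deformation and divide by $\rho_j$. We may then assume that
\begin{equation}\label{norm}
\mu_j'\{|v|,|w|\le2\}\ge\theta,\qquad \mu_j'\{|v-v_\tau|<1,\ |w-w_\tau|<1\}<\theta\quad\text{for every }\tau .
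\end{equation}

Compactify each plane of velocities by a circle at infinity. From now on a \emph{point} is a triple $(x,y,v)$ and a \emph{line} is a triple $(s,b,w)$. These range over compact spaces, so along a subsequence $\mu_j'$ converges weakly to a measure $\mu$. As in Section \ref{crossSection}, $\mu$ is $(C_0,0)$-expanding for Borel boxes. The law of $(x,y)$ has bounded density.

On the support of $\mu$ we have $y=sx+b$, and \eqref{def} holds when $v$ and $w$ are finite. If $v$ is finite and $w$ is infinite in the direction $(\alpha,\beta)$, then $\alpha x+\beta=0$. If $w$ is finite and $v$ is infinite in the direction $(\alpha,\beta)$, then $\beta-s\alpha=0$.

\emph{The boxes.} In the rest of the proof, asymptotic notation refers to $\delta\to0$. Divide the slopes into ranges $[s_0,s_0+\delta)$. For each $s_0$, tile the plane by parallelograms $R$ on which $x$ varies by $\delta$ and $y-s_0x$ varies by $\delta^2$. To each $(s_0,R)$ with $R$ meeting $[-1,1]^2$, associate the set $A$ of points in $R$ and the set $B$ of lines meeting $R$ with slope in $[s_0,s_0+\delta)$. These boxes cover all incidences. Each $R$ has area $\delta^3$, and each point or line belongs to $O(1/\delta)$ boxes. Hence
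\begin{equation}\label{base}
\sum\mu(A)^2=O(\delta^2),\qquad\sum\mu(B)=O(1/\delta).
\end{equation}
By Lemma \ref{boxes}, a set of incidences is null if it can be covered by boxes satisfying \eqref{base} with either $O$ improved to $o$. We use this three times.

\emph{The law of $x$ given the line is absolutely continuous.} Otherwise there is a compact set $Q$ of pairs $(l,x)$ with positive $\mu$-measure whose sections $Q_l$ almost all have length zero. Keep in $B$ only those $l$ for which $Q_l$ meets the range of $x$ on $R$. The length of the $\delta$-neighbourhood of $Q_l$ tends to zero for almost every $l$. So now $\sum\mu(B)=o(1/\delta)$, and $Q$ is null, a contradiction.

\emph{The law of $s$ given the point is absolutely continuous.} Otherwise take a compact set $Q$ of pairs $(p,s)$ in the same way. Keep in $A$ only those $p$ for which $Q_p$ meets $[s_0,s_0+\delta)$. Then $\sum\mu(A)=o(1/\delta)$, while $\mu(A)=O(\delta^3)$. So $\sum\mu(A)^2=o(\delta^2)$, again a contradiction.

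It follows that almost surely $v$ and $w$ are both finite or both infinite. It also follows that the laws of $(x,y,s)$ and of $(s,b)$ are absolutely continuous.

\emph{The law of $v$ given $(x,y)$ has a finite atom, with positive probability.} Suppose not. Restrict to points and lines with $|v|,|w|\le2$; by \eqref{norm} this leaves measure at least $\theta$. Subdivide each $A$ according to the $\delta$-interval $T$ which contains $\dot y-s_0\dot x$. By \eqref{def}, at an incidence in the box this number is determined up to $O(\delta)$ by the line and by $R$. So we can cover by the subdivided boxes while keeping $\sum\mu(B)=O(1/\delta)$.

Let $\psi_{s_0,T}(x,y)$ be the density of the points with $|v|\le2$ and $\dot y-s_0\dot x\in T$. Let $v,v'$ be conditionally independent samples of the velocity given $(x,y)$. By Cauchy--Schwarz and the bound on the density of $(x,y)$,
$$\sum\mu(A)^2\le\delta^3\sum_{s_0,T}\int\psi_{s_0,T}^2\le O(\delta^3)\sum_{s_0}\mathbb P\big(|v|,|v'|\le2,\ |(v-v')\cdot(-s_0,1)|\le\delta\big).$$
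By assumption, $v\ne v'$ almost surely when both are finite. For such a pair, the proportion of the $s_0$ which satisfy the last inequality tends to zero. Dominated convergence gives $\sum\mu(A)^2=o(\delta^2)$, a contradiction.

\emph{Conclusion.} There is therefore a finite Borel function $V$ with $\mu\{v=V(x,y)\}>0$. Let $\Omega\subset[-1,1]^2$ be the set where this event has positive density. Consider the lines $(s,b,w)$ with $w$ finite such that, for a set of $x$ of positive length, the point $(x,sx+b)$ lies in $\Omega$ and satisfies \eqref{def} with velocity $V$. These lines have positive mass, because the law of $x$ given the line is absolutely continuous. Their positions $(s,b)$ therefore cover a set of positive area. Select one such $w=V^*(s,b)$ measurably for almost every such position. Lemma \ref{meas} gives $\tau$ with $V=v_\tau$ on a subset of $\Omega$ of positive area.

Let $A=\{v=v_\tau(x,y)\}$ and $B=\{w=w_\tau(s,b)\}$. Then $\mu(A)>0$. For a line outside $B$, there is at most one value of $x$ at which it can be incident to a point of $A$. So $\mu(A\times B^c)=0$, and in the same way $\mu(A^c\times B)=0$. Hence
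$$\mu(A)=\mu(B)=\mu(A\times B)\le C_0\,\mu(A)^{4/3},$$
which gives $\mu(A\times B)\ge C_0^{-3}=2\theta$. The set $\{|v-v_\tau|<1,\ |w-w_\tau|<1\}$ is open and contains $A\times B$. So its $\mu_j'$-measure exceeds $\theta$ for large $j$. This contradicts \eqref{norm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\eps_0<1/20$. Apply Lemma \ref{core} with $\eps=\eps_0$, and take any deformation of $(\pts',\lines',E')$. Subtract the trivial deformation given by Theorem \ref{macro}, and let $A$ and $B$ be the sets of points and lines which now have velocity zero. Then $\mu(A\times B)\ge\eps_0$. By \eqref{def}, a line with two neighbours in $A$ lies in $B$, and a point with two neighbours in $B$ lies in $A$. Part (3) of Lemma \ref{core} shows that all velocities vanish. So the subconfiguration is rigid.

Since all degrees are at least $3$, we can take two lines through a point of $\pts'$, and two further points on each. No three of these four points are collinear. Apply a projective transformation which makes them rational. Follow it by a generic rational one, so that all points are finite and no line is vertical.

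Let $F$ be the field generated by all the coordinates $x,y,s,b$. Applying a derivation of $F$ to the equations $y=sx+b$ gives a deformation which vanishes at the four points. It is trivial, and a $3\times3$ matrix with four eigenvectors in general position is scalar. So the derivation is zero. A finitely generated field of characteristic zero with no nonzero derivation is a number field.
\end{proof}

\begin{proof}[Proof of Corollary \ref{decomp}]
Put $T=K^{-1}(mn)^{2/3}+K^C(m+n)$. While more than $T$ incidences remain, Theorem \ref{main} lets us remove a rigid configuration with at least $K^{-C}T$ of them. By Theorem \ref{ST} we started with at most $DKT$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{saving}]
Suppose there are $N^{4/3}/K_0$ incidences, and put $K=\max(2,K_0)$. Theorem \ref{ST} gives $K=O(K_0)$. If the second condition in \eqref{hyp} fails, then $2K^{C+1}>N^{1/3}$. If it holds, then Theorem \ref{main} gives $M\ge K^{-C}N$. In both cases $(N/M)^c=O(K_0)$ with $c=1/(3C+3)$.
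\end{proof}

\end{document}
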